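\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\Ls{\mathcal{L}}
\def\Ps{\mathcal{P}}
\def\Es{\mathcal{E}}
\def\Cs{\mathcal{C}}
\def\Ss{\mathcal{S}}
\def\Os{\mathcal{O}}
\def\sB{\mathsf{B}}
\def\sT{\mathsf{T}}
\def\sM{\mathsf{M}}
\def\sC{\mathsf{C}}
\def\sF{\mathsf{F}}
\def\sh{\mathbin{\sharp}}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Whitham's Equations for an Atomistic Chain]{A Priori Analysis of Whitham's Modulation Equations for a Nonlinear Atomistic Chain}
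\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When the atoms of a crystal oscillate on the lattice scale, Whitham's modulation equations are expected to replace the Cauchy--Born model. Dreyer, Herrmann and Mielke conjectured in 2006 that these equations describe the nonlinear atomistic chain, and proved it for the harmonic and the hard sphere chain. In this paper we justify the equations for general smooth potentials, without integrability. We consider any smooth solution of Whitham's system with values in a family of spectrally stable wave trains. If the initial data include an explicit first order corrector, then the chain follows the modulated wave, atom by atom and on the whole macroscopic time interval, with an error of the order of the lattice spacing. The amplitude of the oscillations does not tend to zero in the limit. We verify the stability hypothesis on an open set of wave trains for a class of potentials which includes the Lennard-Jones, Morse, Toda and cubic potentials.
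\end{abstract}

\maketitle

\section{Introduction}

Continuum models of crystals usually assume that neighbouring atoms move alike. The dynamics is then described by the Cauchy--Born wave equation, for as long as its solution is smooth and stable \cite{OT}. The assumption fails once the atoms oscillate on the lattice scale, as they do behind a shock. The oscillations carry a finite part of the energy and change the mean stress, so the continuum model needs further variables.

In the physics literature, the standard model for this situation is the modulation theory of Whitham \cite{Whitham}, which Luke \cite{Luke} recast as a two-scale expansion. The medium is assumed to be locally in a periodic travelling wave, or wave train, whose parameters obey averaged conservation laws. For the atomistic chain, also known as the Fermi--Pasta--Ulam--Tsingou chain, these laws were derived formally in \cite{FV,DHM} and tested numerically in \cite{DH}. Dreyer, Herrmann and Mielke \cite{DHM} conjectured that the true dynamics stays close to the modulated wave train for macroscopic times; see also \cite{GHM}.

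Much less has been proved. The conjecture was established in \cite{DHM} for the harmonic chain and for hard spheres. For the Toda chain, oscillatory continuum limits can be studied by inverse spectral methods \cite{DM}; see \cite{BCK} for recent work on its Whitham system. For other potentials the available theorems concern either states without microscopic oscillations, or amplitudes which vanish in the limit, as in the NLS and KdV regimes \cite{Schneider,SW,HJ,KL}. For Hamiltonian PDEs, Whitham's equations have been justified near plane waves of Schr\"odinger type equations \cite{Grenier,DS,BKS,BKZ}, where a gauge symmetry makes the wave a constant state. There are also results for dissipative systems \cite{DSSS,NR}, and results which identify Whitham's characteristic speeds in the spectrum of a single wave \cite{Serre,JZ,BNR}. We know of no nonlinear justification for a non-integrable chain.

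The purpose of this paper is to give one. Our starting point is the analysis of higher order elasticity by Wang, Wang and Zhang \cite{WWZ}, which builds on the inner expansion of \cite{AG} and the stress representation of \cite{OT}. There, finite differences are expanded inside the potential about the bond midpoints, so that odd orders cancel. The atomistic force is written as the divergence of a stress averaged along bonds, and the resulting high order consistency is combined with the stability of homogeneous states. We carry out the same programme with wave trains in place of homogeneous states. The bond averages give exact conservation laws, which allow the expansion to be continued to any order. The midpoint symmetry removes the first order correction to the phase, which would otherwise cause an error of order one. Stability needs a new argument, because the linearized chain has coefficients which oscillate in space and time, and has a Jordan block associated with the phase.

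Our main result is as follows. Let $\eps$ be the lattice spacing, and let $p(x,t)$, $0\le t\le t_*$, be a smooth solution of Whitham's system with phase $\Theta$ and with values in a stable family of wave trains $W(p,\cdot)$. Then the strains and velocities $w_j=(r_j,v_j)$ of the chain satisfy
\[
\sup_{0\le t\le t_*}\ \sup_{j\in\Z}\ \Big|w_j(t/\eps)-W\big(p(\eps j,t),\Theta(\eps j,t)/\eps\big)\Big|\le C\eps ,
\]
provided the initial data agree up to $O(\eps^2)$ with the modulated wave train plus an explicit corrector of size $\eps$. Stability is meant in a spectral sense, see (H1)--(H3) below, and the theorem itself places no restriction on the amplitude. We prove that (H1)--(H3) hold for wave numbers in $(\pi/2,3\pi/2)$ and small amplitudes, independent of $\eps$, whenever $\phi''>0$ and $\phi''\phi''''<2(\phi''')^2$, where $\phi$ is the potential. This settles the justification problem for stable wave trains and corrected data. We do not prove that the corrector can be omitted; see Remark \ref{rem:data}.

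\subsection{Outline}
\S~\ref{sec:prelim} introduces a calculus for lattice operators with modulated periodic coefficients. In \S~\ref{sec:model} we set up the chain, Whitham's system and the stability hypothesis. The modeling error is analyzed in \S~\ref{sec:cons} and stability in \S~\ref{sec:stab}. The main result is Theorem \ref{thm:main} in \S~\ref{sec:main}. In \S~\ref{sec:ex} we construct stable families, and \S~\ref{sec:concl} lists some open questions.

\subsection{Summary of notations}
We write $\T=\R/2\pi\Z$, $\<g\>$ for the mean over $\theta\in\T$, and $(g,h)=\<g^\dagger h\>$ for vector or matrix valued functions, where $\dagger$ is the conjugate transpose. The components of a two-vector are $g=(g^r,g^v)$. The space $C_b^\infty$ consists of the smooth functions which are bounded together with all derivatives. Microscopic time is $\tau$, and macroscopic time is $t=\eps\tau$. Constants in $\lesssim$ and $O(\cdot)$ do not depend on $\eps$, on time, or on the lattice site.

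\section{Preliminary Results for Modulated Lattice Operators}\label{sec:prelim}

In this section $\Ps$ is an open set of parameters, and $k$ and $\omega>0$ are smooth real functions on $\Ps$.

\subsection{Symbols}
A \emph{symbol} is a smooth complex matrix valued function $a(p,\theta,\xi)=\sum_{l\in\Z}a_l(p,\theta)e^{il\xi}$ on $\Ps\times\T^2$. We usually suppress $p$. With $S_\xi g=e^{i\xi}g(\cdot+k)$, the \emph{Bloch operators} of $a$ are the bounded operators $\hat a(\xi)=\sum_l a_lS_\xi^l$ on $L^2(\T)$. For a constant vector $z$,
\begin{equation}\label{eq:bloch}
\hat a(\xi)(e^{in\theta}z)=e^{in\theta}a(\theta,\xi+nk)z ,
\end{equation}
so they determine $a$. The products and adjoints of Bloch operators have the symbols
\[
(a\sh b)(\cdot,\xi)=\hat a(\xi)\,b(\cdot,\xi),\qquad (a^*)_l(\theta)=a_{-l}(\theta+lk)^\dagger .
\]
The derivative $\partial_\theta$ obeys the Leibniz rule for $\sharp$ and commutes with $*$. If $m$ is independent of $\theta$, then $a\sh m=am$ and $m^*=m^\dagger$. For fixed $p$ this is the smooth rotation algebra, familiar from the theory of magnetic Bloch electrons \cite{Bellissard}.

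\begin{lemma}\label{lem:spec}
Let $a$ be a square symbol, and $\Ls(\xi)=\hat a(\xi)-\omega\partial_\theta$ with domain $H^1(\T)$.
\begin{enumerate}
\item[(i)] $\Ls(\xi)$ has compact resolvent, and its root vectors (generalized eigenvectors) span a dense subspace of $L^2(\T)$.
\item[(ii)] Multiplication by $e^{-in\theta}$ maps the root space of $\Ls(\xi)$ at $\lambda$ onto that of $\Ls(\xi+nk)$ at $\lambda+in\omega$.
\item[(iii)] The set of $(p,\xi,\lambda)$ for which $\Ls(\xi)-\lambda$ is invertible is open. On this set the resolvent is norm continuous, and maps smooth families of functions in $C^\infty(\T)$ to smooth families. The same holds for $\Ls(\xi)^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Keldysh's theorem \cite[Chapter V, \S 10]{GK} states in particular that a bounded perturbation of a self-adjoint operator with Hilbert--Schmidt resolvent has compact resolvent and complete root vectors. Applied to $i\Ls(\xi)$, it gives (i). Part (ii) follows from $e^{-in\theta}\Ls(\xi)e^{in\theta}=\Ls(\xi+nk)-in\omega$.

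For (iii), note that $\Ls$ is a $C^j$ function of $(p,\xi)$ with values in the bounded operators $H^{m+j+1}\to H^m$, for all $m,j\ge0$. If $\Ls-\lambda:H^1\to L^2$ is invertible, then so is $\Ls-\lambda:H^{m+1}\to H^m$, because $\hat a$ is bounded on each $H^m$. The case $j=0$ gives openness, and continuity of the resolvent $G:H^m\to H^{m+1}$. The resolvent identity then gives $\partial G=-G\,\partial(\Ls-\lambda)\,G$ for each parameter derivative. By induction, all derivatives of $G$ exist and are continuous, each with a finite loss of derivatives in $\theta$.
\end{proof}

In particular, Riesz projections, reduced resolvents, simple eigenvalues and their eigenfunctions depend smoothly on $(p,\xi)$.

\subsection{Quantization along a modulation}\label{sec:quant}
Let $p\in C_b^\infty(\R\times[0,t_*])$ take values in a compact set $K\subset\Ps$, and suppose that $\Theta_x=k(p)$ and $\Theta_t=\omega(p)$. Put $p_j=p(\eps j,\eps\tau)$ and $\theta_j=\Theta(\eps j,\eps\tau)/\eps$. For a phase shift $s\in\R$, a symbol $a$ and a smooth function $g(p,\theta)$, define
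\[
(\Op^s(a)y)_j=\sum_l a_l(p_j,\theta_j+s)\,y_{j+l},\qquad \{g\}^s_j=g(p_j,\theta_j+s).
\]
An operator on sequences is called $\Os(\eps^m)$ if its matrix entries are bounded by $C_N\eps^m(1+|j-l|)^{-N}$ for every $N$, uniformly in $\tau$ and $s$. Thus $\Op^s(a)=\Os(1)$.

\begin{lemma}\label{lem:op}
For symbols $a,b$ we have $\partial_s\Op^s(a)=\Op^s(a_\theta)$ and
\begin{gather*}
\Op^s(a)\Op^s(b)=\Op^s(a\sh b)+\Os(\eps),\qquad \Op^s(a)^*=\Op^s(a^*)+\Os(\eps),\\
\partial_\tau\Op^s(a)=\Op^s(\omega a_\theta)+\Os(\eps),\qquad
\big\|\Op^s(a)\{g\}^s-\{\hat a(0)g\}^s\big\|_{\ell^\infty}\lesssim\eps .
\end{gather*}
\end{lemma}

\begin{proof}
We have $|p_{j+l}-p_j|\lesssim\eps|l|$ and $|\theta_{j+l}-\theta_j-lk(p_j)|\lesssim\eps l^2$. In the matrix entries on the left, replace $(p_{j+l},\theta_{j+l})$ by $(p_j,\theta_j+lk(p_j))$. This produces the stated main terms. The errors are as claimed, since the coefficients $a_l,b_l$ and their derivatives decay faster than any power of $l$. For the time derivative use $\dot\theta_j=\omega(p_j)$ and $\dot p_j=O(\eps)$.
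\end{proof}

\section{The Atomistic Model and its Continuum Approximation}\label{sec:model}

\subsection{The atomistic model}
Let $\phi$ be a smooth potential on an open interval. Newton's equations $\ddot u_j=\phi'(u_{j+1}-u_j)-\phi'(u_j-u_{j-1})$, $j\in\Z$, can be written for $w_j=(r_j,v_j)=(u_{j+1}-u_j,\dot u_j)$ as
\begin{equation}\label{eq:chain}
\dot w=\sF(w),\qquad \sF(w)_j=\big(v_{j+1}-v_j,\ \phi'(r_j)-\phi'(r_{j-1})\big).
\end{equation}
We regard this as an ordinary differential equation in $\ell^\infty$, so periodic chains are included. We also set
\[
f(r,v)=(v,\phi'(r)),\qquad d(r,v)=\big(r,\ v,\ \tfrac12v^2+\phi(r)\big).
\]
The components of $d$ are the densities of length, momentum and energy.

\subsection{Wave trains and Whitham's system}
We attach the strain $r_j$ to the bond midpoint $j+\frac12$. A \emph{wave train} is a solution of the form $r_j=R(k(j+\frac12)+\omega\tau)$, $v_j=V(kj+\omega\tau)$, with $\omega>0$ and a nonconstant even profile $U=(R,V)$ on $\T$. The profile solves
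\begin{equation}\label{eq:profile}
\omega U_\theta-\nabla_kf(U)=0,\qquad \nabla_kg=g(\cdot+\tfrac k2)-g(\cdot-\tfrac k2).
\end{equation}
With $W=(R(\cdot+\frac k2),V)$, the wave train is $w_j=W(kj+\omega\tau)$.

A \emph{family} of wave trains consists of smooth functions $U(p,\theta)$ and $\omega(p)$, defined for $p=(k,\bar r,\bar v,\bar e)$ in an open set $\Ps\subset\R^4$, such that
\begin{equation}\label{eq:means}
\<d(U)\>=\<d(W)\>=(\bar r,\bar v,\bar e).
\end{equation}
Let $\sigma=\phi'(R(\cdot-\frac k2))=S_0^{-1}\phi'(W^r)$, and let $q(p)=\<(V,\sigma,V\sigma)\>$ be the mean fluxes. \emph{Whitham's system} is
\begin{equation}\label{eq:whitham}
\partial_tk=\partial_x\omega(p),\qquad \partial_t(\bar r,\bar v,\bar e)=\partial_xq(p).
\end{equation}
We write it as $p_t=A(p)p_x$, where $A=\partial_p(\omega,q)$. In \cite{DHM} the energy law is replaced by the conservation of wave action, which is equivalent for smooth solutions. By the first equation, every solution has a phase $\Theta$ with $\Theta_x=k$ and $\Theta_t=\omega$.

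\subsection{The stability hypothesis}
The linearization of \eqref{eq:chain} at a wave train has solutions $e^{\lambda\tau+i\xi j}g(kj+\omega\tau)$, where $\Ls(\xi)g=\lambda g$ and
\[
\Ls(\xi)g=\hat\sB(\xi)g-\omega g_\theta,\qquad
\hat\sB(\xi)g=\Big((S_\xi-1)g^v,\ (1-S_\xi^{-1})\big(\phi''(W^r)g^r\big)\Big).
\]
This defines a symbol $\sB$. We call the family \emph{stable} if the following hold for all $p\in\Ps$.
\begin{enumerate}
\item[(H1)] The eigenvalue $0$ of $\Ls(0)$ has algebraic multiplicity four.
\item[(H2)] For all $\xi\in\T$, every eigenvalue of $\Ls(\xi)$ has the form $i\nu$ with $\nu\in\R$. It is algebraically simple unless $(\xi,\nu)=(nk,n\omega)$ for some $n\in\Z$.
\item[(H3)] The matrix $A(p)$ has four distinct real eigenvalues.
\end{enumerate}
We shall see that four is the least possible multiplicity. The exceptional points in (H2) are forced by Lemma \ref{lem:spec}(ii).

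The substitution $g^r\mapsto e^{-i\xi/2}g^r(\cdot-\frac k2)$ returns to midpoint variables. It conjugates $\Ls(\xi)$ to the operator with Fourier matrix
\begin{equation}\label{eq:mid}
-in\omega\,\delta_{nn'}+2i\sin\big(\tfrac{\xi+nk}2\big)\,\big\<e^{-i(n-n')\theta}f'(U)\big\> .
\end{equation}
This matrix is purely imaginary, since $U$ is even. Hence the spectrum of $\Ls(\xi)$, with multiplicities, is invariant under $\lambda\mapsto-\bar\lambda$. At $\xi=0$ the operator \eqref{eq:mid} is
\[
Lg=\nabla_k(f'(U)g)-\omega g_\theta .
\]

Put $c(g)=\<d'(W)g\>\in\mathbb C^3$. The linearized conservation laws read
\begin{equation}\label{eq:lincons}
c(\Ls(\xi)g)=(e^{i\xi}-1)\,q_\xi(g),\qquad q_\xi(g)=\big\<(g^v,\ \varsigma,\ \sigma g^v+V\varsigma)\big\>,
\end{equation}
where $\varsigma=S_\xi^{-1}(\phi''(W^r)g^r)$. The first two components are immediate. For the third, integrate the term with $\omega g_\theta$ by parts, and use $\omega W^r_\theta=(S_0-1)V$ and $\omega V_\theta=(S_0-1)\sigma$. This gives
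\[
\big\<(S_0V-V)S_\xi\varsigma+(S_0\sigma-\sigma)g^v+(S_0\sigma)(S_\xi-1)g^v+V(S_\xi-1)\varsigma\big\>,
\]
which equals $(e^{i\xi}-1)\<\sigma g^v+V\varsigma\>$.

Differentiating the profile equation and \eqref{eq:means}, we find
\begin{equation}\label{eq:kernel}
\begin{gathered}
\Ls(0)W_\theta=0,\qquad \Ls(0)\,\partial W=(\partial\omega)W_\theta\quad\text{for }\partial=\partial_{\bar r},\partial_{\bar v},\partial_{\bar e},\\
c(W_\theta)=c(W_k)=0,\qquad \big(c(W_{\bar r}),c(W_{\bar v}),c(W_{\bar e})\big)=I_3 .
\end{gathered}
\end{equation}
So $W_\theta,W_{\bar r},W_{\bar v},W_{\bar e}$ are independent root vectors of $\Ls(0)$ at $0$, for any family.

\begin{lemma}\label{lem:solve}
Assume (H1), and let $\mathcal X$ be the kernel of the Riesz projection of $L$ at $0$. Every smooth $G$ with $\<d'(U)G\>=0$ has a unique representation $G=LY-\gamma U_\theta$ with smooth $Y\in\mathcal X$ and a constant $\gamma$.
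\end{lemma}

\begin{proof}
By the conjugation above we may work with $\Ls(0)$, $W$ and $c$. Let $\Pi$ be the Riesz projection. The operator $\Ls(0)$ is invertible on $\ker\Pi$, and $c\circ\Ls(0)=0$ by \eqref{eq:lincons}. Thus $c$ vanishes on $\ker\Pi$, and $c(\Pi G)=c(G)=0$. By (H1) and \eqref{eq:kernel}, $\Pi G$ is a multiple of $W_\theta$. It remains to invert $\Ls(0)$ on $(1-\Pi)G$.
\end{proof}

In \S\S~\ref{sec:cons}--\ref{sec:main} we fix a stable family, a solution $p\in C_b^\infty(\R\times[0,t_*])$ of \eqref{eq:whitham} with values in a compact set $K\subset\Ps$, and its phase $\Theta$. By (H3), such a solution exists for some $t_*>0$ for any $C_b^\infty$ data with values in a compact subset of $\Ps$. We write $U$ also for $U(p(x,t),\theta)$.

\section{Modeling Error Analysis}\label{sec:cons}

We first derive exact averaged conservation laws for a two-scale ansatz. We then use them to prove consistency of any order.

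\subsection{Midpoint ansatz and averaged stresses}
For a profile $Z(x,t,\theta)\in\R^2$, a phase $\Xi(x,t)$ and a shift $s\in\R$, define the lattice function
\[
[Z,\Xi]^s_j(\tau)=\Big(Z^r\big(x,t,\tfrac{\Xi(x,t)}\eps+s\big)\Big|_{x=\eps(j+\frac12)},\ Z^v\big(x,t,\tfrac{\Xi(x,t)}\eps+s\big)\Big|_{x=\eps j}\Big),
\]
where $t=\eps\tau$. We omit $s$ when $s=0$. A translation by $h$ lattice sites acts on profiles by
\[
\Ss_hZ(x,t,\theta)=Z\Big(x+\eps h,\ t,\ \theta+\int_0^h\Xi_x(x+\eps h',t)\,dh'\Big).
\]
These operators form a group, respect products, and satisfy $\<\Ss_hZ\>(x)=\<Z\>(x+\eps h)$. The residual of the ansatz is
\begin{equation}\label{eq:res}
\begin{gathered}
\partial_\tau[Z,\Xi]^s-\sF([Z,\Xi]^s)=[\Es,\Xi]^s,\\
\Es=(\Xi_t\partial_\theta+\eps\partial_t)Z-f(\Ss_{1/2}Z)+f(\Ss_{-1/2}Z).
\end{gathered}
\end{equation}
The function $\Es$ is smooth in $\eps$ near $0$, and we allow negative $\eps$ in it.

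\begin{lemma}\label{lem:avg}
Let $b=\phi'(Z^r)\,\Ss_{1/2}Z^v+Z^v\,\Ss_{1/2}\phi'(Z^r)$, and define the bond averages
\[
\mathcal Q=\Big(\int_{-1/2}^{1/2}\<f(Z)\>(x+\eps h)\,dh,\ \int_{-1/2}^0\<b\>(x+\eps h)\,dh\Big)\in\R^3 .
\]
\begin{enumerate}
\item[(i)] $\<d'(Z)\Es\>=\eps\,\Cs$, where $\Cs=\partial_t\<d(Z)\>-\partial_x\mathcal Q$.
\item[(ii)] At $\eps=0$, $\mathcal Q$ depends only on the values of $Z(x,t,\cdot)$ and $\Xi_x$. If these are the profile and wave number of a member of the family, then $\mathcal Q$ is its flux $q$.
\item[(iii)] If $\Xi$ is independent of $\eps$ and $Z$ is invariant under $(\theta,\eps)\mapsto(-\theta,-\eps)$, then $\Es$ changes sign under this map, and $\Cs$ is even in $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first term of $\Es$ contributes $\eps\partial_t\<d(Z)\>$. For the other two terms,
\[
d'(Z)\,(\Ss_{1/2}-\Ss_{-1/2})f(Z)=\big((\Ss_{1/2}-\Ss_{-1/2})f(Z),\ b-\Ss_{-1/2}b\big).
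\]
The mean of the right side is $\eps\partial_x\mathcal Q$, which proves (i). For (ii), both terms of $b$ have mean $\<V\sigma\>$ because $U$ is even. For (iii), the map $(\theta,\eps)\mapsto(-\theta,-\eps)$ exchanges $\Ss_h$ and $\Ss_{-h}$, and reverses the sign of $\Xi_t\partial_\theta+\eps\partial_t$.
\end{proof}

\subsection{Consistency of arbitrary order}
For $(Z,\Xi)=(U,\Theta)$, Taylor expansion and \eqref{eq:profile} give $\Es=\eps G_1+O(\eps^2)$, where
\[
G_1=\partial_tU-\tfrac12\Big(\big(\partial_xf(U)\big)(\theta+\tfrac k2)+\big(\partial_xf(U)\big)(\theta-\tfrac k2)\Big)-\tfrac18\omega k_xU_{\theta\theta}.
\]
The \emph{corrector} $Y(x,t,\cdot)$ is defined by
\begin{equation}\label{eq:Y}
LY=G_1,\qquad Y\in\mathcal X .
\end{equation}

\begin{theorem}\label{thm:cons}
Equation \eqref{eq:Y} has a unique solution, which is odd in $\theta$. For each $n\ge3$ there are
\[
Z=U+\eps Y+\sum_{m=2}^{n-1}\eps^mZ_m,\qquad \Xi=\Theta+\sum_{m=2}^{n-1}\eps^m\Xi_m,
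\]
with $Y,Z_m,\Xi_m\in C_b^\infty$ and $\Xi_m(\cdot,0)=0$, such that $\Es=O(\eps^n)$ uniformly.
\end{theorem}

\begin{proof}
Suppose that $(Z,\Xi)$ is a polynomial in $\eps$ with constant term $(U,\Theta)$ and other coefficients in $C_b^\infty$, and that for some $m\ge1$
\begin{equation}\label{eq:ind}
\Es=\eps^mG_m+O(\eps^{m+1}),\qquad \Cs=O(\eps^m).
\end{equation}
For $m=1$ this holds with $(U,\Theta)$, by \eqref{eq:profile}, \eqref{eq:whitham} and Lemma \ref{lem:avg}(ii).

Lemma \ref{lem:avg}(i) gives $\<d'(U)G_m\>=0$. By Lemma \ref{lem:solve}, $G_m=LY_m-\gamma_mU_\theta$, and $Y_m,\gamma_m\in C_b^\infty$ by Lemma \ref{lem:spec}(iii) and the compactness of $K$. After adding $\eps^mY_m$ to $Z$ we have
\[
\Es=-\eps^m\gamma_mU_\theta+O(\eps^{m+1}),\qquad \Cs=\eps^mH_m+O(\eps^{m+1})
\]
for some $H_m\in C_b^\infty$. By (H3), the linear hyperbolic system
\begin{equation}\label{eq:linW}
\partial_tp'-\partial_x(A(p)p')=(\partial_x\gamma_m,-H_m),\qquad p'(\cdot,0)=0,
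\end{equation}
has a solution in $C_b^\infty$. Put $\Xi_m=\int_0^t(\partial_p\omega\,p'+\gamma_m)\,dt'$. By the first row of \eqref{eq:linW}, $\partial_x\Xi_m$ is the $k$-component of $p'$.

Now add $\eps^m(\partial_pU\,p',\Xi_m)$ to $(Z,\Xi)$. At order $\eps^m$, the effect is found by linearizing at $\eps=0$, where $\Es$ is the left side of \eqref{eq:profile}. The increment of $(Z,\Xi_x,\Xi_t)$ is tangent to the family, apart from the extra term $\gamma_m$ in the frequency. Hence $\Es$ changes by $\eps^m\gamma_mU_\theta$. By \eqref{eq:means} and Lemma \ref{lem:avg}(ii), $\Cs$ changes by $\eps^m$ times the last three rows of \eqref{eq:linW}, that is, by $-\eps^mH_m$. So \eqref{eq:ind} holds with $m+1$ in place of $m$.

It remains to examine the step $m=1$. The function $G_1$ is even in $\theta$. The reflection $\theta\mapsto-\theta$ anticommutes with $L$, so it preserves $\mathcal X$. Uniqueness in Lemma \ref{lem:solve} shows that $\gamma_1=0$ and that $Y_1=Y$ is odd. Lemma \ref{lem:avg}(iii), applied to $(U+\eps Y,\Theta)$, gives $H_1=0$. Thus $p'=0$ and $\Xi_1=0$ at this step.
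\end{proof}

We fix $n\ge3$ and put $\tilde w^s=[Z,\Xi]^s$, $\tilde w=\tilde w^0$. Since $(\Xi-\Theta)/\eps=O(\eps)$, we have in $\ell^\infty$, uniformly in $s$ and $\tau$,
\begin{equation}\label{eq:app}
\partial_\tau\tilde w^s=\sF(\tilde w^s)+O(\eps^n),\quad \tilde w^s=\{W\}^s+O(\eps),\quad \partial_s\tilde w^s=\{W_\theta\}^s+O(\eps).
\end{equation}

\section{Stability}\label{sec:stab}

We construct a quadratic form which is conserved by the linearization at a wave train, and which controls every perturbation except a constant shift of the phase. We then quantize it and apply it to the nonlinear problem.

\subsection{Long waves}
The next lemma is the lattice version of a known link between Bloch spectra and Whitham's system \cite{Serre,JZ,BNR}. The rescaling of the Jordan block is also taken from that literature; see \cite{NR}. Only (H1) is used.

By (H1) and compactness we can choose $\nu_0,\xi_0>0$ with the following property. For $p$ near $K$ and $|\xi|\le\xi_0$, we have $4\nu_0<\omega$, and $\Ls(\xi)$ has four eigenvalues in $|\lambda|<\nu_0$ and none in $\nu_0\le|\lambda|\le2\nu_0$. Let $\Pi(\xi)$ be the Riesz projection for these four eigenvalues. For small $\xi_0$, a basis of its range is given by the columns of
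\[
\Phi_0=\Pi(\xi)\big(W_\theta+i\xi W_k,\ W_{\bar r},\ W_{\bar v},\ W_{\bar e}\big).
\]
Define the $4\times4$ matrix $M_0$ by $\Ls(\xi)\Phi_0=\Phi_0M_0$, and let $\Delta=\operatorname{diag}(i\xi,1,1,1)$.

\begin{lemma}\label{lem:long}
There is a smooth matrix $\tilde A(p,\xi)$ with $\Delta M_0=i\xi\tilde A\Delta$ and $\tilde A(p,0)=A(p)$.
\end{lemma}

\begin{proof}
Let $D=\partial_\theta+i\xi\partial_k$. For any smooth $g(p,\theta)$,
\begin{equation}\label{eq:comm}
S_\xi^{\pm1}Dg=D(S_0^{\pm1}g)+O(\xi^2).
\end{equation}
Applying $D$ to the profile equation for $W$ therefore gives $(\Ls(\xi)-i\xi\omega_k)DW=O(\xi^2)$. The operator on the left is boundedly invertible on $\ker\Pi(\xi)$, so $\Pi(\xi)DW=DW+O(\xi^2)$.

It follows that the first column of $M_0$ is $(i\xi\omega_k,0,0,0)^T+O(\xi^2)$. By \eqref{eq:kernel}, the other columns are $(\partial\omega,0,0,0)^T+O(\xi)$. Hence $\tilde A=(i\xi)^{-1}\Delta M_0\Delta^{-1}$ extends smoothly to $\xi=0$, where its first row is $\partial_p\omega$.

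To find the other rows, apply $c$ to $\Ls(\xi)\Phi_0\Delta^{-1}=i\xi\,\Phi_0\Delta^{-1}\tilde A$ and use \eqref{eq:lincons}:
\[
\frac{e^{i\xi}-1}{i\xi}\,q_\xi(\Phi_0\Delta^{-1})=c(\Phi_0\Delta^{-1})\,\tilde A .
\]
By \eqref{eq:kernel}, $c(\Phi_0\Delta^{-1})\to(0\ \ I_3)$ as $\xi\to0$. By \eqref{eq:comm},
\[
q_\xi(DW)=\<D(V,\sigma,V\sigma)\>+O(\xi^2)=i\xi\,\partial_kq+O(\xi^2).
\]
Also $q_0(\partial W)=\partial q$ for $\partial=\partial_{\bar r},\partial_{\bar v},\partial_{\bar e}$. Thus the left side tends to $\partial_pq$.
\end{proof}

\subsection{Normal modes of a wave train}

\begin{proposition}\label{prop:modes}
After shrinking $\Ps$ to a neighbourhood of $K$, there are symbols $\sT$, $\sM$, $\sC_1$, $\sC_2$ and a $1\times2$ symbol $\psi$ with real coefficients $\psi_l$, such that $\sM$ is independent of $\theta$ and, for $p\in K$,
\begin{gather}
\omega\sT_\theta+\sT\sh\sB=\sM\sh\sT,\qquad \sM^*=-\sM,\label{eq:N1}\\
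\hat\sT(0)W_\theta=0,\qquad \hat\psi(0)W_\theta=1,\label{eq:N2}\\
I_2=W_\theta\sh\psi+\sC_1\sh\sT,\qquad (e^{i\xi}-1)\sh\psi=\sC_2\sh\sT.\label{eq:N3}
\end{gather}
\end{proposition}

\begin{proof}
By (H3) and Lemma \ref{lem:long} we may decrease $\xi_0$ so that $\tilde A$ has four simple eigenvalues $s_1,\dots,s_4$, with smooth spectral projections $\pi_1,\dots,\pi_4$. The $s_m$ are real, by (H2) for $\xi\ne0$ and by (H3) for $\xi=0$, and we label them in increasing order.

\textbf{Step 1: A partition of the spectrum.}
Let $\Sigma$ be the closed set of $(p,\xi,\nu)\in K\times\T\times\R$ such that $i\nu$ is an eigenvalue of $\Ls(\xi)$. It is invariant under the bijection $J(p,\xi,\nu)=(p,\xi+k,\nu+\omega)$.

Choose real cutoffs $\chi_0(\xi)$, supported in $|\xi|<\xi_0$ and equal to one near $0$, and $\chi(\nu)$, supported in $|\nu|<2\nu_0$ and equal to one for $|\nu|\le\nu_0$. Set $\rho_0=\chi_0(\xi)\chi(\nu)$. The smooth function $\zeta=1-\sum_{n\in\Z}\rho_0\circ J^n$ is $J$-invariant and vanishes near the exceptional points of (H2). Take $\eta\in C_c^\infty(\R)$ with $\sum_n\eta(\cdot+n)=1$. Then the support of $\zeta\,\eta(\nu/\omega)$ meets $\Sigma$ in a compact set of simple eigenvalues.

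Cover this set by finitely many open boxes, indexed by $\iota\ge1$, in each of which the spectrum is the graph of one smooth simple eigenvalue $M_\iota=i\nu_\iota(p,\xi)$ with a smooth eigenfunction $\Phi_\iota$. A partition of unity gives smooth real functions $\rho_\iota$, compactly supported in the boxes, whose sum is $\zeta\,\eta(\nu/\omega)$ on $\Sigma$. Consequently
\begin{equation}\label{eq:pu}
\sum_{\iota\ge0}\sum_{n\in\Z}\rho_\iota\circ J^n=1\quad\text{on }\Sigma .
\end{equation}

For $\iota\ge1$ put $\chi_\iota(p,\xi)=\rho_\iota(p,\xi,\nu_\iota(p,\xi))$. For all $\iota\ge0$, let $\Pi_\iota$ be the Riesz projection onto the span of $\Phi_\iota$, and let $\tilde\Phi_\iota=\Pi_\iota^*\Phi_\iota\,(\Phi_\iota,\Phi_\iota)^{-1}$ be the dual basis. Then $\Pi_\iota g=\Phi_\iota(\tilde\Phi_\iota,g)$ and $\Ls^*\tilde\Phi_\iota=\tilde\Phi_\iota M_\iota^\dagger$. If $g$ is a root vector of $\Ls(\xi)$ at $i\nu$, our choices give
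\begin{equation}\label{eq:weight}
\chi_\iota(p,\xi)\,\Pi_\iota(\xi)g=\rho_\iota(p,\xi,\nu)\,g .
\end{equation}

\textbf{Step 2: Analysis and synthesis.}
Let $\chi_\iota'(p,\xi)$ be a real cutoff, equal to one on the support of $\chi_\iota$ and supported where $\Phi_\iota$ is defined. Define the symbols
\[
a_\iota=(\chi_\iota\tilde\Phi_\iota)^*,\qquad b_\iota=\chi_\iota'\Phi_\iota .
\]
Then $\chi_\iota'\sh a_\iota=a_\iota$. The equation for $\tilde\Phi_\iota$ says that $\omega\partial_\theta a_\iota^*+\sB^*\sh a_\iota^*=a_\iota^*\sh(\chi_\iota'M_\iota)^*$. Its adjoint is
\begin{equation}\label{eq:inter}
\omega\partial_\theta a_\iota+a_\iota\sh\sB=(\chi_\iota'M_\iota)\sh a_\iota .
\end{equation}
From \eqref{eq:bloch} we obtain
\begin{align}
\hat a_\iota(\xi)g&=\sum_ne^{in\theta}\chi_\iota(\xi+nk)\,\big(\tilde\Phi_\iota(\cdot,\xi+nk),e^{-in\theta}g\big),\label{eq:ahat}\\
\hat b_\iota(\xi)\hat a_\iota(\xi)g&=\sum_ne^{in\theta}\chi_\iota(\xi+nk)\,\Pi_\iota(\xi+nk)(e^{-in\theta}g).\notag
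\end{align}
By Lemma \ref{lem:spec}(ii), \eqref{eq:weight} and \eqref{eq:pu}, the bounded operator $\sum_\iota\hat b_\iota\hat a_\iota$ fixes every root vector of $\Ls(\xi)$. By Lemma \ref{lem:spec}(i) it is the identity. Hence
\begin{equation}\label{eq:complete}
\sum_{\iota\ge0}b_\iota\sh a_\iota=I_2 .
\end{equation}

\textbf{Step 3: The symbols $\sT$ and $\psi$.}
Let $\psi$ be the first row of $a_0$. Let $\sT$ be the column of blocks
\[
(\chi_0'\pi_m\Delta)\sh a_0\quad(1\le m\le4),\qquad a_\iota\quad(\iota\ge1).
\]
Lemma \ref{lem:long} gives $\pi_m\Delta M_0=i\xi s_m\pi_m\Delta$. So \eqref{eq:inter} implies \eqref{eq:N1}, with a diagonal $\sM$ whose entries are $i\xi s_m\chi_0'$ and $i\nu_\iota\chi_\iota'$.

Next take $\xi=0$ and $g=W_\theta$ in \eqref{eq:ahat}. The function $e^{-in\theta}W_\theta$ is an eigenfunction of $\Ls(nk)$ with the multiple eigenvalue $in\omega$. Therefore all terms with $\iota\ge1$ vanish, and so do those with $\iota=0$ and $n\ne0$. We find $\hat a_0(0)W_\theta=(1,0,0,0)^T$. This vector is annihilated by $\Delta$ at $\xi=0$, which proves \eqref{eq:N2}.

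Call a symbol a \emph{multiple} if it has the form $\sC\sh\sT$. The $a_\iota$ with $\iota\ge1$ are multiples. Since $\sum_m\pi_m=I_4$, so are the last three rows of $a_0$ and $(i\xi\chi_0')\sh\psi$. If a column symbol $h$ vanishes at $\xi=0$, then
\[
h\sh\psi=\frac{h\chi_0'}{i\xi}\sh(i\xi\chi_0')\sh\psi
\]
is a multiple as well. The choice $h=e^{i\xi}-1$ gives the second identity in \eqref{eq:N3}. For the first, let $h$ be the first column of $b_0$ minus $W_\theta$, and use \eqref{eq:complete}.

Finally, let $\bar a$ denote the symbol with coefficients $\overline{a_l}$. This conjugation respects $\sharp$ and $*$, and fixes $\sB$, $W_\theta$ and $e^{i\xi}$. We may therefore replace $\psi$ by $\frac12(\psi+\bar\psi)$, append the block $\bar\sT$ to $\sT$, and replace $\sM$ by $\operatorname{diag}(\sM,\bar\sM)$.
\end{proof}

\subsection{Nonlinear stability}

\begin{theorem}\label{thm:stab}
Let $n\ge3$. There are $\eps_0,c_0,C>0$ with the following property. If $0<\eps\le\eps_0$ and $\|w(0)-\tilde w(0)\|_{\ell^\infty}\le\delta\le c_0\eps^{3/2}$, then the solution $w$ of \eqref{eq:chain} exists on $[0,t_*/\eps]$, and on this interval
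\[
\|w(\tau)-\tilde w(\tau)\|_{\ell^\infty}\le C\eps^{-1}(\delta+\eps^{n-1}).
\]
\end{theorem}

\begin{proof}
Near each site $j$ we compare $w$ with $\tilde w^s$ for a shift $s=\vartheta_j$ adapted to that site. Put $y^s=w-\tilde w^s$ and
\[
\Gamma(s)=\Op^s(\psi)y^s,\qquad N(s)=\Op^s(\sT)y^s,\qquad m_j(s)=\sum_l\frac{|y_l^s|}{(1+|l-j|)^{5}} .
\]
We work with $|s|\le s_0$, where $s_0$ is a small constant, and on a time interval on which
\begin{equation}\label{eq:boot1}
\|y^0\|_{\ell^\infty}\le\eps^{1/2}.
\end{equation}

\textbf{Step 1: Identities at a fixed shift.}
By \eqref{eq:app},
\[
\partial_\tau y^s_j=(\Op^s(\sB)y^s)_j+O\Big(\eps^n+\sum_{|l-j|\le1}\big(\eps|y_l^s|+|y_l^s|^2\big)\Big).
\]
Lemma \ref{lem:op}, Proposition \ref{prop:modes} and \eqref{eq:app} now give, with all terms evaluated at the same $s$,
\begin{gather}
\partial_s\Gamma_j=-1+O(\eps+m_j),\qquad \partial_sN_j=O(\eps+m_j),\qquad \partial_\tau\Gamma_j=O(m_j+\eps^n),\label{eq:s1}\\
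\partial_\tau N_j=(\Op(\sM)N)_j+O(\eps m_j+m_j^2+\eps^n),\label{eq:s2}\\
y_j^s=\{W_\theta\}_j^s\,\Gamma_j+(\Op^s(\sC_1)N)_j+O(\eps m_j),\label{eq:s3}\\
\Gamma_{j+1}-\Gamma_j=(\Op^s(\sC_2)N)_j+O(\eps m_j).\label{eq:s4}
\end{gather}
Here $\Op(\sM)$ does not depend on $s$.

\textbf{Step 2: The local phase.}
The function $\Gamma_j$ is real, and $m_j(s)\lesssim\eps^{1/2}+s_0$. So for small $s_0$ and $\eps$ we have $\partial_s\Gamma_j\le-\frac12$ on $[-s_0,s_0]$. Hence $\Gamma_j$ has a unique zero $\vartheta_j(\tau)$ there, and $|\vartheta_j|\lesssim\|y^0\|_{\ell^\infty}$. By the implicit function theorem, whose bounds are uniform in $j$, the curve $\vartheta$ is $C^1$ in $\ell^\infty$. Define
\[
\alpha_j=N_j(\vartheta_j),\qquad \beta_j=|y_j^{\vartheta_j}|+|\vartheta_{j+1}-\vartheta_j| .
\]
At $\tau=0$ the sequences $\vartheta,\alpha,\beta$ are $O(\delta)$. We restrict the time interval further by requiring
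\begin{equation}\label{eq:boot2}
\|\beta\|_{\ell^\infty}\le\eps .
\end{equation}

Write $(\mathcal Kz)_j=\sum_l(1+|l-j|)^{-3}|z_l|$, and let $\beta_{jl}$ be the sum of $\beta$ over the sites between $j$ and $l$, both included. Then
\[
|\vartheta_l-\vartheta_j|+|y_l^{\vartheta_j}|\lesssim\beta_{jl}\le\eps(1+|l-j|),\qquad m_j(\vartheta_j)\lesssim(\mathcal K\beta)_j\lesssim\eps .
\]
For $s$ between $\vartheta_j$ and $\vartheta_l$ we have $m_l(s)\lesssim m_l(\vartheta_l)+|s-\vartheta_l|\lesssim\eps(1+|l-j|)$. So \eqref{eq:s1} gives $|N_l(\vartheta_j)-\alpha_l|\lesssim\eps(1+|l-j|)\beta_{jl}$. It follows that, for any matrix $(Q_{jl})$ of class $\Os(1)$,
\begin{equation}\label{eq:swap}
\sum_lQ_{jl}N_l(\vartheta_j)=\sum_lQ_{jl}\alpha_l+O\big(\eps(\mathcal K\beta)_j\big).
\end{equation}

Evaluate \eqref{eq:s3} and \eqref{eq:s4} at $s=\vartheta_j$. We have $\Gamma_j(\vartheta_j)=0$ and $|\Gamma_{j+1}(\vartheta_j)|\ge\frac12|\vartheta_{j+1}-\vartheta_j|$. Together with \eqref{eq:swap} this yields
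\begin{equation}\label{eq:coerc}
\beta_j\lesssim(\mathcal K\alpha)_j+\eps(\mathcal K\beta)_j .
\end{equation}
Next differentiate $\Gamma_j(\vartheta_j)=0$ and $\alpha_j=N_j(\vartheta_j)$ in time. By \eqref{eq:s1}, \eqref{eq:s2} and \eqref{eq:swap},
\begin{equation}\label{eq:evol}
|\dot\vartheta_j|\lesssim(\mathcal K\beta)_j+\eps^n,\qquad
\dot\alpha_j=(\Op(\sM)\alpha)_j+O\big(\eps(\mathcal K\beta)_j+\eps^n\big).
\end{equation}

\textbf{Step 3: The energy estimate.}
Fix a site $j_0$, and set $\mu_j=(1+\eps|j-j_0|)^{-1}$ and $\|z\|_\mu=\|\mu z\|_{\ell^2}$. Then
\[
|z_{j_0}|\le\|z\|_\mu\lesssim\eps^{-1/2}\|z\|_{\ell^\infty},\qquad |\mu_j/\mu_l-1|\le\eps|j-l| .
\]
Thus $\mathcal K$ is bounded in $\|\cdot\|_\mu$, and \eqref{eq:coerc} gives $\|\beta\|_\mu\lesssim\|\alpha\|_\mu$ for small $\eps$. Moreover, $\mu\Op(\sM)\mu^{-1}$ is skew-adjoint up to $\Os(\eps)$, by Lemma \ref{lem:op} and \eqref{eq:N1}. So \eqref{eq:evol} implies
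\[
\frac d{d\tau}\|\alpha\|_\mu^2\lesssim\eps\|\alpha\|_\mu^2+\eps^{n-1/2}\|\alpha\|_\mu .
\]
Put $\delta'=\delta+\eps^{n-1}$. We apply Gronwall's inequality for $\tau\le t_*/\eps$, and then integrate the bound for $\dot\vartheta$. This gives
\[
\|\alpha\|_\mu+\|\beta\|_\mu+\eps\|\vartheta\|_\mu\lesssim\eps^{-1/2}\delta' .
\]
The inequality $|z_{j_0}|^2\le2\|z\|_{\ell^2}\|z_{\cdot+1}-z\|_{\ell^2}$, applied to $z=\mu\vartheta$, shows that
\[
|\vartheta_{j_0}|^2\lesssim\|\vartheta\|_\mu\big(\|\beta\|_\mu+\eps\|\vartheta\|_\mu\big)\lesssim(\delta'/\eps)^2 .
\]
The constants do not depend on $j_0$, and $|y^0_j|\lesssim\beta_j+|\vartheta_j|$. Hence
\[
\|\beta\|_{\ell^\infty}\lesssim\eps^{-1/2}\delta',\qquad \|y^0\|_{\ell^\infty}\lesssim\eps^{-1}\delta' .
\]
Since $\delta'\le c_0\eps^{3/2}+\eps^2$, these bounds improve \eqref{eq:boot1} and \eqref{eq:boot2} by a factor two when $c_0$ and $\eps_0$ are small. By continuity, the solution exists and the bounds hold up to $\tau=t_*/\eps$.
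\end{proof}

\section{A Priori Error Estimates}\label{sec:main}

We now combine consistency and stability. Recall that $[U,\Theta]$ is the modulated wave train, with the strain sampled at the bond midpoints and the velocity at the atoms.

\begin{theorem}[A priori error estimate]\label{thm:main}
Let a family of wave trains satisfy (H1)--(H3) on $\Ps$. Let $p\in C_b^\infty(\R\times[0,t_*])$ be a solution of Whitham's system \eqref{eq:whitham} with values in a compact subset of $\Ps$. Let $\Theta$ be its phase and $Y$ the corrector \eqref{eq:Y}. There are $\eps_0,c_1,C>0$ such that, if $0<\eps\le\eps_0$ and
\[
\big\|w(0)-[U+\eps Y,\Theta](0)\big\|_{\ell^\infty}\le\delta\le c_1\eps^{3/2},
\]
then the solution of \eqref{eq:chain} exists on $[0,t_*/\eps]$ and
\begin{equation}\label{eq:main}
\sup_{0\le\tau\le t_*/\eps}\big\|w(\tau)-[U,\Theta](\tau)\big\|_{\ell^\infty}\le C\Big(\eps+\frac\delta\eps\Big).
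\end{equation}
Moreover, for each $n\ge3$ and $(Z,\Xi)$ as in Theorem \ref{thm:cons}, the solution with data $[Z,\Xi](0)$ is $[Z,\Xi]+O(\eps^{n-2})$ in $\ell^\infty$ on the same interval.
\end{theorem}

\begin{proof}
\textbf{Step 1: Consistency.} Take $n=3$ in Theorem \ref{thm:cons}. Since $\Xi=\Theta$ at $t=0$, we have $\|w(0)-\tilde w(0)\|_{\ell^\infty}\le\delta+C\eps^2$. Since $\Xi-\Theta=O(\eps^2)$, we have $\tilde w=[U,\Theta]+O(\eps)$ at all times.

\textbf{Step 2: Stability.} With $c_1=c_0/2$, Theorem \ref{thm:stab} applies for small $\eps$. It gives $\|w-\tilde w\|_{\ell^\infty}\lesssim\eps+\delta/\eps$, and \eqref{eq:main} follows. The last assertion is Theorem \ref{thm:stab} with $\delta=0$.
\end{proof}

Since $[U,\Theta]=\{W\}^0+O(\eps)$, the case $\delta=O(\eps^2)$ is the estimate stated in the introduction. It also identifies the macroscopic limit of the chain.

\begin{corollary}
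Under the assumptions of Theorem \ref{thm:main}, let $F$ be smooth near the range of $W$, and let $\eta\in C_c^\infty(\R\times(0,t_*))$. Then
\[
\eps\sum_j\int\eta(\eps j,t)F(w_j(t/\eps))\,dt=\iint\eta\,\<F(W(p,\cdot))\>\,dx\,dt+O(\eps+\delta/\eps).
\]
In particular, the strain, velocity and energy of the chain converge weakly to $(\bar r,\bar v,\bar e)$.
\end{corollary}

\begin{proof}
By \eqref{eq:main} we may replace $w$ by $\{W\}^0$. Write $F(W)=\<F(W)\>+\omega g_\theta$ with $g$ smooth and periodic. Then $\{\omega g_\theta\}^0=\eps\frac d{dt}\{g\}^0+O(\eps)$, and this term contributes $O(\eps)$ after an integration by parts. The remaining term is a Riemann sum.
\end{proof}

\begin{remark}[Initial data]\label{rem:data}
The term $\delta/\eps$ in \eqref{eq:main} is sharp. Take a constant $p$ at which $\partial_{(\bar r,\bar v,\bar e)}\omega\ne0$. A change of size $\delta$ in these parameters changes the frequency by an amount of order $\delta$, and hence the phase at time $t_*/\eps$ by an amount of order $\delta/\eps$. So no uniform approximation can hold for all data within $O(\eps)$ of the modulated wave, and the first order term of the data has to be specified. Our theorem covers the choice $\eps Y$. It does not cover the uncorrected data $w(0)=[U,\Theta](0)$.
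\end{remark}

\section{Examples of Stable Families}\label{sec:ex}

We now verify the hypotheses for wave trains of small but fixed amplitude. The existence of such waves is classical \cite{Iooss,DHM}. Condition \eqref{eq:BF} below is the defocusing condition of weakly nonlinear theory; compare \cite{Tsurui}. The discriminant argument in Step 3 is modelled on the analysis of modulational instability in \cite{HurJ}. We write $\phi_m=\phi^{(m)}(\bar r)$, and $E=\bar e-\frac12\bar v^2-\phi(\bar r)$ for the energy of the oscillations.

\begin{theorem}\label{thm:ex}
Let $\mathcal D$ be a bounded open set of pairs $(k,\bar r)$ on whose closure $\frac\pi2<k<\frac{3\pi}2$, $\phi_2>0$ and
\begin{equation}\label{eq:BF}
\phi_2\phi_4\sin^2\tfrac k2<\phi_3^2\big(1+\sin^2\tfrac k2\big).
\end{equation}
Then there are $E_0>0$ and a stable family of wave trains on
\[
\Ps=\{p:\ (k,\bar r)\in\mathcal D,\ \bar v\in\R,\ 0<E<E_0\}.
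\]
\end{theorem}

\begin{proof}
Put $c_s=\sqrt{\phi_2}$ and $\Omega(\kappa)=2c_s|\sin\frac\kappa2|$. Then $c_g:=\Omega'(k)=c_s\cos\frac k2$ and $\Omega''(k)=-\frac14\Omega(k)$. We use that $\Omega(\kappa+\kappa')\le\Omega(\kappa)+\Omega(\kappa')$, with equality only if $\Omega(\kappa)\Omega(\kappa')=0$. In particular, $\Omega(nk)<n\Omega(k)$ for $n\ge2$. All choices below are uniform on the closure of $\mathcal D$.

\textbf{Step 1: The family.}
Let $\mathcal A_k$ multiply the $n$th Fourier coefficient by $2\sin(nk/2)/n$ and annihilate constants, so that $\partial_\theta\mathcal A_k=\nabla_k$. We obtain solutions of \eqref{eq:profile} from
\begin{equation}\label{eq:fix}
\omega^2(R-\bar r)=\mathcal A_k^2\phi'(R),\qquad V=\bar v+\omega^{-1}\mathcal A_k\phi'(R).
\end{equation}
Set $R=\bar r+a(\cos\theta+z)$, where $z$ contains only the modes $\cos n\theta$ with $n\ge2$, and divide the first equation by $a$. The resulting equation is $C^1$ in $H^m$ for each $m\ge1$, because the second $k$-derivative of $4\sin^2(nk/2)/n^2$ is bounded uniformly in $n$. At $a=0$ it has the solution $(\omega,z)=(\Omega(k),0)$. Its derivative in $(\omega,z)$ is invertible there, since $\Omega(k)^2-\Omega(nk)^2/n^2$ is bounded away from zero for $n\ge2$.

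The implicit function theorem gives a locally unique solution in $H^1$ for small $|a|$. As $\mathcal A_k^2:H^m\to H^{m+1}$ is continuous in $k$, the solution is continuous in every $H^m$, and the linearization is invertible on every $H^m$. So the solution is $C^1$ in every $H^m$. Repeated differentiation, as in Lemma \ref{lem:spec}(iii), shows that it is smooth in $(k,\bar r,a,\theta)$.

By uniqueness, replacing $a$ by $-a$ translates the wave by $\pi$. Hence $\omega$, $E$ and $q$ are even in $a$, and are smooth functions of $a^2$. The second Fourier mode of \eqref{eq:fix} gives
\[
R=\bar r+a\cos\theta+a^2\frac{\phi_3\cot^2(k/2)}{4\phi_2}\cos2\theta+O(a^3).
\]
Also $V=\bar v+c_sa\cos\theta+O(a^2)$ and $E=\frac12\phi_2a^2+O(a^4)$. So for small $a>0$ we have a family parametrized by $p$. The first Fourier mode of \eqref{eq:fix} and the definition of $q$ give
\begin{equation}\label{eq:exp}
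\begin{gathered}
\omega=\Omega(k)+\omega_1E+O(E^2),\qquad \<\sigma\>=\phi_1+\gamma E+O(E^2),\\
\<V\sigma\>=\bar v\<\sigma\>+c_gE+O(E^2),
\end{gathered}
\end{equation}
with remainders smooth in $(k,\bar r,E)$, where
\[
\omega_1=\frac{\Omega(k)}{8\phi_2^2}\Big(\phi_4+\frac{\phi_3^2}{\phi_2}\cot^2\frac k2\Big),\qquad \gamma=\frac{\phi_3}{2\phi_2}.
\]

\textbf{Step 2: The spectrum at $a=0$.}
The eigenvalues of $\Ls(\xi)$ are $i(\pm\Omega(\xi+nk)-n\omega)$, $n\in\Z$. Two of them coincide only if
\[
\pm\Omega(\kappa+mk)\pm\Omega(\kappa)=m\Omega(k),\qquad \kappa=\xi+nk,\quad m\ge0,
\]
where the two signs are equal if $m=0$. For $m=0$ this forces $\Omega(\kappa)=0$. For $m=1$, strict subadditivity forces $\Omega(\kappa)\Omega(\kappa+k)=0$. For $m\ge3$ there is no solution, since $3\Omega(k)>3\sqrt2c_s>4c_s$. For $m=2$ both signs must be positive, because $\Omega(2k)<2\Omega(k)$. With $\kappa'=\kappa+k$ the left side is then
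\[
4c_s\max\big\{|\sin\tfrac k2\cos\tfrac{\kappa'}2|,\ |\cos\tfrac k2\sin\tfrac{\kappa'}2|\big\}.
\]
Since $|\cos\frac k2|<\sin\frac k2$, it equals $2\Omega(k)$ only if $\kappa'\in2\pi\Z$. In every case the multiple eigenvalue is at one of the exceptional points of (H2). At $(\xi,\nu)=(0,0)$ the multiplicity is four: $n=0$ contributes twice, and $n=\pm1$ once each.

For small $\xi$ and $a$ there are thus exactly four eigenvalues near zero. For $a\neq0$ and $\xi=0$ they all vanish, by \eqref{eq:kernel}. This proves (H1).

\textbf{Step 3: The four small eigenvalues.}
Consider the characteristic polynomial $\nu^4+\sum_{m=1}^4h_m(\xi,a)\nu^{4-m}$ of $-i\Ls(\xi)$ on the corresponding subspace. Its coefficients are smooth, real by \eqref{eq:mid}, and even in $a$. By Lemma \ref{lem:long}, $h_m$ vanishes to order $m$ at $\xi=0$ for $a\ne0$, and so by continuity also for $a=0$. Therefore
\[
P(s;\xi,a)=s^4+\sum_{m=1}^4\xi^{-m}h_m(\xi,a)s^{4-m}
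\]
has smooth real coefficients. The small eigenvalues are $i\xi$ times its roots, and $P(s;0,a)=\det(s-A(p))$ for $a\ne0$. Complex conjugation maps $\Ls(\xi)$ to $\Ls(-\xi)$, so $P$ is also even in $\xi$.

At $a=0$ the roots are $\pm2c_s\sin(\xi/2)/\xi$ and $\pm(\Omega(k\pm\xi)-\Omega(k))/\xi$. As $\xi\to0$ they tend to $\pm c_s$ and to the double root $c_g$. Near $(\xi,a)=(0,0)$, $P$ therefore has two simple real roots near $\pm c_s$, and a smooth real quadratic factor with roots near $c_g$. By evenness, the discriminant of this factor is
\begin{equation}\label{eq:disc}
\Omega''(k)^2\xi^2+\Lambda a^2+O(\xi^4+a^4)
\end{equation}
for some $\Lambda$, and the mean of its roots is $c_g+O(\xi^2+a^2)$. Consequently
\begin{equation}\label{eq:det1}
\det(c_g-A(p))=\tfrac14(c_s^2-c_g^2)\Lambda a^2+O(a^4).
\end{equation}

We compute this determinant in the variables $(k,\bar r,\bar v,E)$. By \eqref{eq:whitham},
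\[
E_t=(\<\sigma\>-\phi_1)\bar v_x+(\<V\sigma\>-\bar v\<\sigma\>)_x .
\]
So by \eqref{eq:exp}, the matrix $c_g-A$ is similar to
\[
\begin{pmatrix}0&-\gamma\Omega(k)&0&-\omega_1\\0&c_g&-1&0\\0&-c_s^2&c_g&-\gamma\\0&0&0&0\end{pmatrix}+O(E),
\]
and its lower left entry is $-\Omega''(k)E+O(E^2)$. Only that entry can have a nonzero cofactor at $E=0$. Hence
\begin{align*}
\det(c_g-A)&=-\Omega''(k)\big(\gamma^2\Omega(k)-\omega_1(c_s^2-c_g^2)\big)E+O(E^2)\\
&=\frac{\Omega(k)^2}{32\phi_2^2}\Big(\phi_3^2\big(1+\sin^2\tfrac k2\big)-\phi_2\phi_4\sin^2\tfrac k2\Big)E+O(E^2).
\end{align*}
By \eqref{eq:BF} and \eqref{eq:det1}, $\Lambda>0$. So \eqref{eq:disc} is positive in a punctured neighbourhood of $(0,0)$, and $P$ has four distinct real roots there. At $\xi=0$ this is (H3). For $0<|\xi|<\xi_0$ and small $a$ it shows that the eigenvalues in $|\lambda|<\nu_0$ are simple and imaginary, where $\xi_0$ and $\nu_0$ do not depend on $a$.

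\textbf{Step 4: The other eigenvalues.}
All eigenvalues satisfy $|\operatorname{Re}\lambda|\le\|\hat\sB\|\le C$. By Lemma \ref{lem:spec}(ii), for small $a$ it suffices to consider $|\operatorname{Im}\lambda|\le\frac23\Omega(k)$. After removing $\{|\xi|<\xi_0,|\lambda|<\nu_0\}$ we are left with a compact set of pairs $(\xi,\lambda)$. By Step 2, it contains only simple imaginary eigenvalues at $a=0$. By continuity of the Riesz projections, its eigenvalues remain simple for small $a$. The symmetry $\lambda\mapsto-\bar\lambda$ keeps them on the imaginary axis. This proves (H2).
\end{proof}

Condition \eqref{eq:BF} holds for all $k$ if $\phi_2\phi_4<2\phi_3^2$. This covers the standard potentials, for $\bar r$ near their minimum:
\[
\begin{array}{l|c|c}
&\phi(r)&\phi_2\phi_4/\phi_3^2\text{ at the minimum}\\\hline
\text{cubic}&\frac12r^2+\frac13r^3&0\\
\text{Morse}&e^{-2r}-2e^{-r}&7/9\\
\text{Lennard-Jones}&r^{-12}-2r^{-6}&53/63\\
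\text{Toda}&e^{-r}+r&1
\end{array}
\]
For these chains Theorem \ref{thm:main} applies with no unverified hypothesis. By \eqref{eq:exp}, the mean stress differs from the Cauchy--Born stress $\phi'(\bar r)$ by $\gamma E+O(E^2)$, and this difference persists as $\eps\to0$.

\section{Conclusion and future work}\label{sec:concl}

We have proved that Whitham's equations describe the nonlinear atomistic chain, for corrected initial data, as long as their solution is smooth and stays in a compact set of stable wave trains. The proof combines a midpoint expansion of any order with an energy built from the normal modes of the wave trains.

The first open question concerns uncorrected data. They excite other normal modes with amplitude $O(\eps)$. The energy estimate alone does not give \eqref{eq:boot2} for these modes, so dispersive estimates seem to be needed.

The second is the extent of the stable set. At larger amplitudes, (H1)--(H3) can be examined through the eigenvalues of $\Ls(\xi)$ in a compact region. For $0<k<\pi/2$ there are additional resonances already at zero amplitude, and we expect them to produce weak instabilities for generic potentials.

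The third is the extension to longer interaction ranges and to higher dimensions. The calculus of \S~\ref{sec:prelim} does not depend on the range. In higher dimensions, crossings of eigenvalues would have to be treated.

\begin{thebibliography}{99}

\bibitem{AG} M.~Arndt and M.~Griebel. Derivation of higher order gradient continuum models from atomistic models for crystalline solids. \emph{Multiscale Model. Simul.}, 4:531--562, 2005.

\bibitem{Bellissard} J.~Bellissard. $C^*$-algebras in solid state physics: 2D electrons in a uniform magnetic field. In \emph{Operator Algebras and Applications, Vol.~2}. Cambridge University Press, 1988.

\bibitem{BNR} S.~Benzoni-Gavage, P.~Noble, and L.~M. Rodrigues. Slow modulations of periodic waves in Hamiltonian PDEs, with application to capillary fluids. \emph{J. Nonlinear Sci.}, 24:711--768, 2014.

\bibitem{BCK} G.~Biondini, C.~Chong, and P.~G. Kevrekidis. On the Whitham modulation equations for the Toda lattice and the quantitative description of its dispersive shocks. \emph{Physica D}, 469:134315, 2024.

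\bibitem{BKS} T.~J. Bridges, A.~Kostianko, and G.~Schneider. A proof of validity for multiphase Whitham modulation theory. \emph{Proc. R. Soc. A}, 476:20200203, 2020.

\bibitem{BKZ} T.~J. Bridges, A.~Kostianko, and S.~Zelik. Validity of the hyperbolic Whitham modulation equations in Sobolev spaces. \emph{J. Differential Equations}, 274:971--995, 2021.

\bibitem{DM} P.~Deift and K.~T.-R. McLaughlin. A continuum limit of the Toda lattice. \emph{Mem. Amer. Math. Soc.}, 131(624), 1998.

\bibitem{DSSS} A.~Doelman, B.~Sandstede, A.~Scheel, and G.~Schneider. The dynamics of modulated wave trains. \emph{Mem. Amer. Math. Soc.}, 199(934), 2009.

\bibitem{DH} W.~Dreyer and M.~Herrmann. Numerical experiments on the modulation theory for the nonlinear atomic chain. \emph{Physica D}, 237:255--282, 2008.

\bibitem{DHM} W.~Dreyer, M.~Herrmann, and A.~Mielke. Micro-macro transition in the atomic chain via Whitham's modulation equation. \emph{Nonlinearity}, 19:471--500, 2006.

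\bibitem{DS} W.-P. D\"ull and G.~Schneider. Validity of Whitham's equations for the modulation of periodic traveling waves in the NLS equation. \emph{J. Nonlinear Sci.}, 19:453--466, 2009.

\bibitem{FV} A.-M. Filip and S.~Venakides. Existence and modulation of traveling waves in particle chains. \emph{Comm. Pure Appl. Math.}, 52:693--735, 1999.

\bibitem{GHM} J.~Giannoulis, M.~Herrmann, and A.~Mielke. Continuum descriptions for the dynamics in discrete lattices: derivation and justification. In \emph{Analysis, Modeling and Simulation of Multiscale Problems}. Springer, 2006.

\bibitem{GK} I.~C. Gohberg and M.~G. Krein. \emph{Introduction to the Theory of Linear Nonselfadjoint Operators}. American Mathematical Society, 1969.

\bibitem{Grenier} E.~Grenier. Semiclassical limit of the nonlinear Schr\"odinger equation in small time. \emph{Proc. Amer. Math. Soc.}, 126:523--530, 1998.

\bibitem{HJ} Y.~Hong and J.~Jang. Long-time Korteweg--de Vries approximation for the Fermi--Pasta--Ulam--Tsingou system. arXiv:2609.30668, 2026.

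\bibitem{HurJ} V.~M. Hur and M.~A. Johnson. Modulational instability in the Whitham equation for water waves. \emph{Stud. Appl. Math.}, 134:120--143, 2015.

\bibitem{Iooss} G.~Iooss. Travelling waves in the Fermi--Pasta--Ulam lattice. \emph{Nonlinearity}, 13:849--866, 2000.

\bibitem{JZ} M.~A. Johnson and K.~Zumbrun. Rigorous justification of the Whitham modulation equations for the generalized Korteweg--de Vries equation. \emph{Stud. Appl. Math.}, 125:69--89, 2010.

\bibitem{KL} H.~Koch and R.~Liu. The Fermi--Pasta--Ulam system and the Korteweg--de Vries equation: a low-regularity continuum limit. arXiv:2609.27190, 2026.

\bibitem{Luke} J.~C. Luke. A perturbation method for nonlinear dispersive wave problems. \emph{Proc. Roy. Soc. London Ser. A}, 292:403--412, 1966.

\bibitem{NR} P.~Noble and L.~M. Rodrigues. Whitham's equations for modulated roll-waves in shallow flows. Preprint, 2010.

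\bibitem{OT} C.~Ortner and F.~Theil. Justification of the Cauchy--Born approximation of elastodynamics. \emph{Arch. Ration. Mech. Anal.}, 207:1025--1073, 2013.

\bibitem{Schneider} G.~Schneider. Bounds for the nonlinear Schr\"odinger approximation of the Fermi--Pasta--Ulam system. \emph{Appl. Anal.}, 89:1523--1539, 2010.

\bibitem{SW} G.~Schneider and C.~E. Wayne. Counter-propagating waves on fluid surfaces and the continuum limit of the Fermi--Pasta--Ulam model. In \emph{International Conference on Differential Equations (Berlin, 1999)}, pages 390--404. World Scientific, 2000.

\bibitem{Serre} D.~Serre. Spectral stability of periodic solutions of viscous conservation laws: large wavelength analysis. \emph{Comm. Partial Differential Equations}, 30:259--282, 2005.

\bibitem{Tsurui} A.~Tsurui. Wave modulations in anharmonic lattices. \emph{Progr. Theoret. Phys.}, 48:1196--1203, 1972.

\bibitem{WWZ} Y.~Wang, H.~Wang, and L.~Zhang. A priori analysis of a higher order nonlinear elasticity model for an atomistic chain with periodic boundary condition. arXiv:1905.07110, 2019.

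\bibitem{Whitham} G.~B. Whitham. Non-linear dispersive waves. \emph{Proc. Roy. Soc. London Ser. A}, 283:238--261, 1965.

\end{thebibliography}

\end{document}
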